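\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\s}[1]{\mathscr{#1}}
\newcommand{\Oh}{\widehat{\mathscr{O}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Fl}{\mathscr{F}\!\ell}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
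\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Vanishing above the middle degree at finite level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a uniform finite level form of the Calegari--Emerton vanishing conjecture for arbitrary Shimura varieties. A mod $p$ class above the middle degree dies after a bounded number of steps in the tower at $p$, and the bound depends neither on the level at $p$ nor on the tame level. For Shimura varieties of Hodge type and almost all $p$, a single step is enough.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime number $p$. The completed cohomology of a Shimura variety vanishes above the middle degree. Equivalently, each class modulo $p^s$ in such a degree dies somewhere in the tower at $p$. The purpose of this paper is to bound the level at which it dies. The only special input for general Shimura varieties is Rodr\'iguez Camargo's description of the Faltings extension by means of the Hodge--Tate period map \cite{RC}.

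\subsection{Main results}

Let $(\G,X)$ be a Shimura datum of dimension $d\geq 1$, and let $\Sh_K$ be the complex Shimura variety of neat level $K$. Choose an embedding $\G_{\Q_p}\subset \GL_h$ and a neat level $K^p_0K_0$ with $K_0\subset \GL_h(\Z_p)$. Put
\[
K_n=\{k\in K_0 : k\equiv 1 \bmod p^n\}.
\]
We write $H^i_?$ for either Betti cohomology or Betti cohomology with compact support. For Shimura varieties, the vanishing conjecture of Calegari and Emerton \cite{CE} takes the form
\begin{equation}\label{eqCE}
\varinjlim_n H^i_?(\Sh_{K^pK_n},\Z/p^s)=0 \qquad (i>d).
\end{equation}
Scholze \cite{Sch} obtained this with compact support for data of Hodge type, and Hansen--Johansson \cite{HJ} treated data of pre-abelian type. For arbitrary data, Rodr\'iguez Camargo \cite[Theorem 1.1.3]{RC} showed that completed cohomology vanishes above degree $d$ once $p$ is inverted. He \cite{He} then proved \eqref{eqCE} for ordinary cohomology and arbitrary data. There are also results for smaller towers \cite{CGJ}, and on perfectoidness at large primes beyond the pre-abelian case, see for instance \cite{Par}.

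These are all statements at infinite level. They give no bound on the level at which a class dies. We prove the following.

\begin{theo}[Section \ref{SubsecGeneral}]\label{TheoMain}
Let $(\G,X)$ and $p$ be arbitrary. There is an integer $c\geq 0$ with the following property. For all open subgroups $K^p\subset K^p_0$, all $n\geq 0$, and all $j,m,s\geq 1$ with $s\leq jm$, the pullback
\[
H^{d+j}_?(\Sh_{K^pK_n},\Z/p^s)\longrightarrow H^{d+j}_?(\Sh_{K^pK_{n+m+c}},\Z/p^s)
\]
is zero.
\end{theo}

This implies \eqref{eqCE}, and the proof uses none of the vanishing theorems above. For data of Hodge type we also control the dependence on $p$. Fix a symplectic embedding with a lattice, and let $K(N)$ denote the principal congruence subgroups. For each $p$, define the groups $K_n$ using this lattice and $K_0^pK_0=K(3)$.

\begin{theo}[Section \ref{SubsecHodge}]\label{TheoHodge}
Suppose that $(\G,X)$ is of Hodge type. Then Theorem \ref{TheoMain} holds with $c=0$ for all but finitely many $p$. Consequently, there is an integer $N_0\geq 1$ such that
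\[
H^{d+j}_?(\Sh_{K(N)},\Z/M^j)\longrightarrow H^{d+j}_?(\Sh_{K(N_0NM)},\Z/M^j)
\]
is zero for all positive integers $j,M,N$ with $3\mid N$.
\end{theo}

\begin{cor}\label{CoroSiegel}
For each $g$ there is a number $p_0(g)$ such that, for all primes $p\geq p_0(g)$, all $N\geq 1$ and all $i>g(g+1)/2$, the restriction map between principal congruence subgroups of $\mathrm{Sp}_{2g}(\Z)$
\[
H^i(\Gamma(N),\F_p)\longrightarrow H^i(\Gamma(Np),\F_p)
\]
is zero.
\end{cor}

Uniformity in $K^p$ gives a bound for mod $p$ Betti numbers in which the tame level may vary freely.

\begin{cor}[Section \ref{SubsecBetti}]\label{CoroBetti}
In the setting of Theorem \ref{TheoMain} there are $A,\gamma>0$ such that, for all $K^p\subset K^p_0$, $n\geq0$ and $i\neq d$,
\[
\dim H^i_?(\Sh_{K^pK_n},\F_p)\leq A\,p^{-\gamma n}\deg(\Sh_{K^pK_n}/\Sh_{K_0^pK_0}).
\]
\end{cor}

\begin{remark}
Theorem \ref{TheoHodge} is sharp for $n=0$ and $m=1$. Take a Hilbert modular variety of dimension $j$, attached to a field $F$ in which $p$ is unramified. On the top compactly supported cohomology of a component, the pullback is multiplication by $|\mathrm{SL}_2(\mathcal O_F/p)|$, which has valuation exactly $j$. We do not claim that the range $s\leq jm$ is optimal at deep level. We also do not know whether $c=0$ works for all $p$, and beyond Hodge type we do not bound $c$ as $p$ varies.
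\end{remark}

The proof compares the tower with the Kummer tower of local coordinates $T_1,\dots,T_d$. It rests on two estimates, each with an error $\eps$ independent of the level.
\begin{itemize}
\item The cover of level $K^pK_n$ splits over discs of radius $|p|^{n+\eps}$.
\item On this cover, the Kummer classes of the $T_i$ in $H^1(\Oh^+)$ are divisible by $p^n$ up to a factor $p^\eps$.
\end{itemize}
Together they determine the local cohomology of $\Oh^+$ at every level, up to a power of $p$ proportional to $\eps$. If $\eps$ is small, this gives Theorem \ref{TheoHodge}. In general, a second argument disposes of the torsion of bounded exponent.

Several ideas are borrowed. We use Tate's normalized traces \cite{Tate}, the symmetrization argument of Deligne--Illusie \cite{DI}, and the d\'ecalage functor as in \cite{BMS}. As in \cite{Sch,RC,He}, the vanishing ultimately comes from the cohomological dimension of a spectral space. The use of ramification in valued residue fields for this problem is due to He \cite{He}. Proposition \ref{PropTame} is a uniform form of Kisin's local constancy theorem \cite{Kis}. Its proof combines Dwork's generic discs with an argument in the spirit of Miki \cite{Mik}.

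\subsection{Overview of the paper}
Section \ref{SecPrelim} fixes notation and proves a lemma on cyclic extensions. Section \ref{SecDiscs} bounds the radius on which a local system becomes trivial. In Section \ref{SecCoho} we deduce vanishing from the two estimates above, for covers of any smooth projective variety. In Section \ref{SecShimura} we verify the estimates for Shimura varieties.

\section{Preliminaries}\label{SecPrelim}

Put $C=\mathbb C_p$, with valuation normalized by $v(p)=1$. We fix isomorphisms $C\simeq\mathbb C$ and $\Z_p(1)\simeq\Z_p$, and compatible powers $p^a\in C$ for $a\in\Q$. Betti and \'etale cohomology are identified. For a function $f$ on a rigid space, $v(f)$ is the infimum of the valuations of its values. The letters $\delta,\eps$ denote positive rational numbers.

\subsection{Pro-Kummer-\'etale cohomology}
Let $\X$ be the adic space of a smooth projective variety over $C$ of pure dimension $d$, with the log structure of a strict normal crossings divisor. We follow \cite{DLLZ}. Fibre products are saturated, and cohomology is pro-Kummer-\'etale unless another site is indicated. For $V\to\X$ Kummer-\'etale, $V^\circ$ is the complement of the boundary.

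Let $\s F$ be $\Oh^+$ in the case of ordinary cohomology. In the case of compact support, let it be the ideal of $\Oh^+$ of functions vanishing on the boundary. For $Y\to \X$ finite Kummer-\'etale, the primitive comparison theorem gives almost isomorphisms
\begin{equation}\label{eqPrim}
H^i_?(Y^\circ,\Z/p^s)\otimes\mathcal O_C\longrightarrow H^i(Y,\s F/p^s).
\end{equation}
See \cite[Theorem 6.2.1]{DLLZ} and \cite[Theorem 2.2.1]{LLZ}, or Step 1 in the proof of \cite[Theorem 6.2.6]{RC}. The left side vanishes for $i>2d$. The spectral space $|Y|$ has cohomological dimension at most $d$, cf.\ the proof of \cite[Corollary IV.2.2]{Sch}.

A \emph{chart} on an affinoid open $U\subset\X$ is an \'etale map $T=(T_1,\dots,T_d)$ to a product of unit tori and unit discs, such that the boundary is $T_1\cdots T_d=0$. For $V\to U$ quasi-compact and Kummer-\'etale, let $V_k\to V$ be obtained by adjoining $p^k$-th roots of the $T_i$. Its group is $\Gamma/\Gamma_k$, where $\Gamma=\Z_p^d$ and $\Gamma_k=p^k\Gamma$.

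We call $V$ \emph{small} if the tower of roots of all orders of the $T_i$ over $V$ is log affinoid perfectoid. An affinoid is small if its chart is a composite of rational embeddings and finite \'etale maps, or the generic fibre of an \'etale map of affine formal schemes. Smallness passes to finite Kummer-\'etale covers, and to opens whose preimage in the tower is rational \cite[Section 5.3]{DLLZ}.

Let $M_k$ be $\s O^+(V_k)$ or its ideal of functions vanishing on the boundary, according to the choice of $\s F$. Let $M$ be the $p$-adic completion of $\varinjlim M_k$. For small $V$ there are almost isomorphisms
\begin{equation}\label{eqGroup}
H^b(\Gamma_k,M)\to H^b(V_k,\s F),\qquad H^b(\Gamma_k,M/p)\to H^b(V_k,\s F/p).
\end{equation}
Indeed, $\Oh^+$ is almost acyclic on the tower, and invariants under its prime-to-$p$ part are exact. The ideal is treated by writing it modulo $p^s$, up to almost isomorphism, as the colimit of the free modules generated by $(T_1\cdots T_d)^{1/p^k}$.

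The coordinate functions $\gamma\mapsto\gamma_i$ on $\Gamma$ define the Kummer classes $e_i\in H^1(V,\Oh^+)$. Over the tower, $d\log T_i$ has a lift $\omega_i$ to the Faltings extension
\begin{equation}\label{eqFalt}
0\to\Oh\to\s E\to\Omega^1(\log)\otimes\Oh\to0
\end{equation}
with $\gamma\omega_i-\omega_i=\gamma_i$, for a suitable choice of sign in \eqref{eqFalt}. Hence the map $\Omega^1(\log)(V)\to H^1(V,\Oh)$ given by $d\log T_i\mapsto e_i$ is independent of the chart.

\subsection{Discs and depth}
For rational $a>0$, let $D_a$ be the closed polydisc $\{u:v(u_i-1)\geq a\text{ for }1\leq i\leq d\}$.

\begin{definition}
Let $V$ be Kummer-\'etale over an affinoid with a chart. A \emph{disc of depth $a$} at a point $y$ of $V^\circ$ is a map $\phi:D_a\to V$ with $\phi(1)=y$ and $T_i(\phi(u))=u_iT_i(y)$. It is unique if it exists. We say that $V$ has \emph{depth $\leq a$} if such a disc exists at each $y\in V^\circ(C)$.
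\end{definition}

\begin{lem}\label{LemTransfer}
Suppose that $V$ is affinoid, and that $V$ and the chart are defined over a complete subfield $L\subset C$.
\begin{enumerate}
\item $V$ has finite depth.
\item Let $S$ be a set of points of $V_L^\circ$, with values in complete extensions of $L$, such that $v(f)=\inf_{y\in S}v(f(y))$ for all $f\in\s O(V_L)$. If discs of depth $a$ exist at the points of $S$, then $V$ has depth $\leq a'$ for all $a'>a$.
\end{enumerate}
\end{lem}
\begin{proof}
The commuting derivations $\partial_i=T_i\,\partial/\partial T_i$ act on $\s O(V_L)$. The Taylor expansion
\[
\tau(f)=\sum_{\nu\in\mathbb N^d}\binom{\partial}{\nu}f\cdot(u-1)^\nu
\]
is a ring homomorphism to $\s O(V_L)[[u-1]]$ sending $T_i$ to $u_iT_i$. Suppose that
\begin{equation}\label{eqCauchy}
v\Big(\binom\partial\nu f\Big)\geq v(f)-a|\nu|\quad\text{for all $f$ and $\nu$.}
\end{equation}
Then $\tau$ defines a map $V\times D_{a'}\to V$ for each $a'>a$, which provides the discs. Since the $\partial_i$ are bounded, \eqref{eqCauchy} holds for some $a$. In case (2), it is Cauchy's inequality on the discs at the points of $S$.
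\end{proof}

\subsection{Cyclic extensions of valued fields}
Let $E\supset C$ be a complete valued field of rank one. For a finite \'etale $E$-algebra $E'$ put
\[
\dd(E'/E)=\inf_{x\neq0}\big(v(\Tr x)-v(x)\big)\geq0.
\]
This is additive in towers of fields.

\begin{lem}\label{LemCyclic}
Let $E_N/E$ be a $\Z/p^N$-torsor, and $E_k$ its subtorsor of degree $p^k$. If $\dd(E_N/E)\leq b$ and $pb<r\leq N$, then $\dd(E_k/E)\leq pb/r$ for $k\leq N-r$.
\end{lem}
\begin{proof}
Passing to a component only removes split layers at the bottom. So we may assume that the $E_k=E(t_k)$ are fields, with $t_0\in E$ and $t_{k+1}^p=t_k$. Put $\dd_k=\dd(E_{k+1}/E_k)$ and
\[
\lambda_k=\min\Big(\frac p{p-1},\ \sup_{x\in E_k^\times}v(t_kx^{-p}-1)\Big),\qquad \beta_k=\frac p{p-1}-\lambda_k .
\]
We record three inequalities.

(i) $\dd_k\leq\beta_k$. If $v(t_kx^{-p}-1)\geq\lambda$ with $0\leq\lambda\leq p/(p-1)$, then $z=t_{k+1}/x-1$ has valuation at least $\lambda/p$. Now use $\Tr(z^{p-1})=\pm p$.

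(ii) If $\dd_k<1/(p-1)$, then $\beta_k\leq p\dd_k$. Let $w\in E_{k+1}$ be integral with $v(\Tr w)=\dd<1/(p-1)$. The element $x=\Tr(wt_{k+1})/\Tr(w)$ satisfies $v(x/t_{k+1}-1)\geq 1/(p-1)-\dd$. Hence $v(x^p/t_k-1)\geq p/(p-1)-p\dd$.

(iii) If $k\geq1$ and $\beta_k\leq1$, then $\beta_{k-1}+\dd_{k-1}\leq\beta_k$. For integral $y\in E_k$, the norm of $1+y$ to $E_{k-1}$ is $1+\mathrm N(y)+\Tr(y')$ with $v(y')\geq v(y)$. Taking norms in $t_k=x^p(1+y)$ gives
\[
\lambda_{k-1}\geq\min\big(p/(p-1),\ p\lambda_k,\ \lambda_k+\dd_{k-1}\big).
\]
Here $p\lambda_k\geq p/(p-1)$. So either the claim holds, or $\beta_{k-1}=0$. In the latter case it follows from (i).

By additivity there is $l\geq N-r$ with $\dd_l\leq b/r<1/p$. Then $\beta_l\leq pb/r<1$ by (ii). Applying (iii) repeatedly gives $\dd(E_l/E)=\sum_{k<l}\dd_k\leq\beta_l$.
\end{proof}

\section{Local systems on discs}\label{SecDiscs}

\subsection{$p$-adic local systems}\label{SubsecPadic}
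Consider polydiscs over a complete algebraically closed extension of $\Q_p$. They have trivial Picard group, so each $\mu_N$-torsor on $D_a$ is the Kummer torsor of a unit $f$ with $f(1)=1$. Such a unit has $v(f-1)>t$ on $D_{a+t}$, for all $t\geq0$. It follows that:
\begin{itemize}
\item a torsor under an abelian group of exponent $N$ splits on $D_{a+v(N)+1}$;
\item a torsor under a group of order $p^t$ splits on $D_{a+2t}$;
\item a torsor under a pro-$\ell$ group, $\ell\neq p$, splits on $D_a$.
\end{itemize}

\begin{lem}\label{LemPadic}
Let $\mathbb L$ be a $\Z_p$-local system on $D_a$ which is trivial modulo $p^4$. For all $n\geq0$, it is trivial modulo $p^n$ on $D_{a+n}$.
\end{lem}
\begin{proof}
For $n\geq2$, the lifts of a trivialization of $\mathbb L/p^n$ to one of $\mathbb L/p^{n+2}$ form a torsor under a power of $\Z/p^2\simeq\mu_{p^2}$. We claim that $\mathbb L/p^n$ has a trivialization on $D_{a+n-2}$ for which each component of this torsor has a Kummer unit $\exp(\lambda)$ with $\lambda(1)=0$ and $v(\lambda)>2$. For $n=2$ take $\lambda=0$.

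Assume the claim for $n$. The roots $\exp(\lambda/p)$ give a trivialization modulo $p^{n+1}$ on the same disc. The reduction modulo $p$ of the next torsor is the torsor of $p$-th roots of $\exp(\lambda/p)$. So its Kummer units can be written $\exp(\lambda/p)f^p$, with $f$ a unit and $f(1)=1$. On $D_{a+n-1}$ we have $v(\lambda/p)>2$ and $v(f-1)>1$. Thus $\lambda/p+p\log f$ proves the claim for $n+1$.
\end{proof}

\subsection{$\ell$-adic local systems}
The $p$-part of $|\GL_h(\F_\ell)|$ is unbounded as $\ell$ varies. Nevertheless, a radius independent of $\ell$ exists for local systems with a common field of definition.

\begin{prop}\label{PropTame}
Let $U$ be an affinoid with a chart, both defined over a finite extension $L/\Q_p$, and let $h\geq1$. There is a number $a$ such that, for all primes $\ell\neq p$, every Kummer-\'etale $\Z_\ell$-local system of rank $h$ on $U_L$ is trivial on all discs of depth $a$ in $U$.
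\end{prop}
\begin{proof}
As pro-$\ell$ torsors split on discs, it suffices to bound the depth of the associated $\GL_h(\F_\ell)$-torsor $V\to U$. By Lemma \ref{LemTransfer}, it suffices to split it on a disc of bounded depth centred at a geometric point above a given Shilov point of $U_L$. There are finitely many Shilov points. The completed residue field $E$ of such a point is discretely valued, and its valuation ring is a completed localization of $\s O^+(U_L)$.

\emph{Step 1. Reduction to an abelian $p$-group.} By \eqref{eqCauchy} for $U$, the Taylor expansion extends to $\tau:E\to\s O(D_{a_0,E})$ for some integer $a_0$. For $f\in E^\times$, the function $\tau(f)/f$ is a unit with value $1$ at the centre, so $v(\tau(f)/f-1)>0$. By Hensel's lemma, $\tau$ extends to a map $E^t\to\s O(D_{a_0,E^t})$, equal to the identity at the centre, for every finite tame extension $E^t/E$.

Let $E'/E$ be the Galois extension cut out by $V$, let $P$ be its wild inertia group, and take $E^t=(E')^P$. On $D_{a_0,E^t}$ our torsor reduces to a $P$-torsor whose fibre at the centre is $E'$. A $p$-subgroup of $\GL_h(\F_\ell)$ is monomial over $\overline\F_\ell$. Hence $P$ has an abelian normal subgroup $A$ of index dividing $h!$.

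The $P/A$-torsor splits geometrically on $D_{a_1}$, where $a_1=a_0+2v(h!)$. Its section through a point of the central fibre is unique, so it is defined over $E''=(E')^A$. We obtain an $A$-torsor on $D_{a_1,E''}$. It remains to show that all $\Z/p^k$-torsors on $D_{a_1,E''}$ split geometrically at a depth independent of $\ell$, $k$ and $E''$.

\emph{Step 2. Galois invariance.} Fix a complete discretely valued extension $E_0/E$ with algebraically closed residue field. Let $\Omega$ be its completed algebraic closure, $G$ its absolute Galois group, and $\chi$ the cyclotomic character. Let $H\subset G$ be the subgroup fixing $E''$. Then $v([G:H])\leq v(h!)$.

Over $\Omega$, the torsor has a Kummer unit $f$ with $f(1)=1$. Since the torsor is defined over $E''$, the units $\sigma f$ and $f^{\chi(\sigma)}$ agree modulo $p^k$-th powers for $\sigma\in H$. On $D_{a_1+1}$, the function $\lambda=\log f$ is integral, and $v(\sigma\lambda-\chi(\sigma)\lambda)\geq k$.

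Let $b\neq0$ be a coefficient of $\lambda$ in the variables $(u_i-1)/p^{a_1+1}$, and suppose that $t=k-v(b)>1$. Extend the logarithm equivariantly to $\Omega^\times$, and put $y=\log b$. Then
\[
v\big(\sigma y-y-\log\chi(\sigma)\big)\geq t\qquad(\sigma\in H).
\]
By corestriction, $[G:H]\log\chi$ vanishes in $H^1(G,\Omega/p^t\mathcal O_\Omega)$. So $\log\chi$ is congruent modulo $p^{t-v(h!)}$ to a coboundary with values in $\Omega$.

By Tate's theorem \cite[Section 3]{Tate}, $H^1(G,\Omega)$ is an $E_0$-line spanned by $\log\chi$. The coboundaries have finite codimension in the Banach space of cocycles, so they are closed. Hence $\log\chi$ is at positive distance from them. Thus $t\leq c_0$, for a constant $c_0\geq1$ depending only on $E_0$ and $h$.

We conclude that $v(\lambda)\geq k-c_0$. On $D_{a_1+c_0+3}$ we have $v(\lambda)\geq k+2$, and $\exp(\lambda/p^k)$ is a $p^k$-th root of $f$.
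\end{proof}

\section{Cohomology of Kummer-\'etale covers}\label{SecCoho}

In this section $\eps\geq1/(p-1)$. The symbol $O(\eps)$ denotes a non-negative rational number bounded by $\eps$ times a constant depending only on $d$. Almost isomorphisms are absorbed in the error terms.

\subsection{Normalized traces}

\begin{lem}\label{LemTate}
Let $V$ have depth $\leq a$. Let $k$ and $\delta$ be such that $v(u-1)\geq\delta$ implies $v(u^{p^k}-1)\geq a$. For a finite order character $\psi$ of $\Gamma_k$, let $M^\psi\subset\varinjlim_l M_l$ be its eigenspace. Then
\[
p^{d\delta}\varinjlim_l M_l\subset\bigoplus_\psi M^\psi\subset\varinjlim_l M_l .
\]
\end{lem}
\begin{proof}
Let $f\in M_l$ with $l\geq k$, and let $y\in V_l^\circ(C)$. Put $q=p^{l-k}$ and $\Delta=\{u:v(u^q-1)\geq\delta\}$. Let $\phi$ be the disc at the image of $y$ in $V$. We have a map
\[
\Delta^d\to V_l,\qquad u\mapsto\big(\phi(u^{p^l}),\ u\,T^{1/p^l}(y)\big),
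\]
whose restriction to $\mu_q^d$ is the orbit map of $\Gamma_k/\Gamma_l$.

For an integral function $F$ on $\Delta$ and an integer $t$,
\[
\frac1q\sum_{\zeta^q=1}\zeta^{t}F(\zeta)=\sum_{\zeta^q=1}\operatorname{Res}_\zeta\frac{u^{t}F(u)\,du}{u(u^q-1)}.
\]
The space $\Delta$ is a disjoint union of closed discs of radius less than $1$, and $v(u^q-1)=\delta$ at their Gauss points. So the sum of the residues in each disc has valuation at least $-\delta$. Apply this in each variable to the pullback of $f$. We find that each $\psi$-component of $f$ has valuation at least $-d\delta$ at $y$.
\end{proof}

\begin{definition}
A small $V$ is \emph{$(n,\eps)$-regular} if it has depth $\leq n+\eps$ and $p^\eps e_i\in p^nH^1(V,\Oh^+)$ for all $i$. We then choose classes $e_i'$ with $p^ne_i'=p^\eps e_i$. For $I\subset\{1,\dots,d\}$, we write $e_I'$ for their cup product over $i\in I$.
\end{definition}

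\begin{prop}\label{PropLocal}
Let $V$ be $(n,\eps)$-regular.
\begin{enumerate}
\item There is $w\in\s O^+(V_n)$ with $\Tr_{V_n/V}(w)=p^{O(\eps)}$.
\item For every $b$, the map $\bigoplus_{|I|=b}M_0\cdot e_I'\to H^b(V,\s F)$ is injective, and its cokernel is killed by $p^{O(\eps)}$. In particular, the torsion of $H^b(V,\s F)$ is killed by $p^{O(\eps)}$.
\end{enumerate}
\end{prop}
\begin{proof}
We use \eqref{eqGroup}. Lemma \ref{LemTate} applies with $k=n$ and $\delta=\eps$. For $\psi\neq1$, multiplication by $\zeta_p-1$ is null-homotopic on the Koszul complex of $\Gamma_n$ acting on $M^\psi$. Therefore
\begin{equation}\label{eqLeveln}
M_n\otimes\textstyle\bigwedge^b\Hom(\Gamma_n,\Z_p)\longrightarrow H^b(\Gamma_n,M)
\end{equation}
is injective, with cokernel killed by $p^{O(\eps)}$. Let $\tilde e_i(\gamma)=\gamma_i/p^n$ be the standard basis of $\Hom(\Gamma_n,\Z_p)$. The class $\res(e_i')-p^\eps\tilde e_i$ is torsion, hence killed by $p^{O(\eps)}$.

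For (1), take $\s F=\Oh^+$. In degree $d$, corestriction from $\Gamma_n$ to $\Gamma$ is surjective. By \eqref{eqLeveln} there is $w\in\s O^+(V_n)$ with
\[
p^{O(\eps)}e_1'\cdots e_d'=\cores(w\,\tilde e_1\cdots\tilde e_d).
\]
Restricting to $\Gamma_n$ and inverting $p$ gives $\Tr(w)=p^{O(\eps)}$.

For (2), injectivity follows by restriction to $\Gamma_n$. If $x\in H^b(\Gamma,M)$, then \eqref{eqLeveln} gives $p^{O(\eps)}w\res(x)=\sum_If_I\res(e_I')$ with $f_I\in M_n$. By the projection formula, $p^{O(\eps)}\Tr(w)x=\sum_I\Tr(f_I)e_I'$.
\end{proof}

\begin{lem}\label{LemKill}
For every $\delta$ there is an integer $r$ with the following property. If $V$ is small of depth $\leq a$ and $k\geq a+r$, then $H^b(V,\s F/p)\to H^b(V_k,\s F/p)$ is killed by $p^\delta$ for all $b>0$.
\end{lem}
\begin{proof}
Put $\delta'=\delta/(d+2)$. Choose $r_0$ such that $v(\zeta_{p^{r_0}}-1)\leq\delta'$, and such that $v(u-1)\geq\delta'$ implies $v(u^{p^{r_0}}-1)\geq1$. Lemma \ref{LemTate} applies to $l=\lceil a\rceil+r_0$ and $\delta'$. So multiplication by $p^{d\delta'}$ on $M/p$ factors $\Gamma_l$-equivariantly through $\bigoplus_\psi M^\psi/p$.

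If $\psi$ has order greater than $p^{r_0}$, then $H^b(\Gamma_l,M^\psi/p)$ is killed by $p^{\delta'}$. Otherwise $\Gamma_{l+r_0}$ acts trivially on $M^\psi/p$, and restriction from $\Gamma_{l+r_0}$ to $\Gamma_{l+r_0+1}$ is zero in positive degrees. Take $r=2r_0+2$.
\end{proof}

\subsection{Vanishing up to bounded torsion}
Fix a locally free $\s O^+$-lattice $\Omega^+\subset\Omega^1(\log)$ on $\X$. One exists because the bundle extends to a formal model. A chart on $U$ is \emph{$\eps$-adapted} if $\Omega^+$ is free on $U$ and
\[
p^\eps\Omega^+\subset\textstyle\bigoplus_i\s O^+d\log T_i\subset p^{-\eps}\Omega^+.
\]

\begin{prop}\label{PropDivisible}
There is a constant $B$, depending only on $d$, with the following property. Let $Y'\to Y$ be a map of finite Kummer-\'etale covers of $\X$. Suppose that $Y$ has a finite open cover such that, for each non-empty intersection $V$ of its members:
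\begin{itemize}
\item $V$ is $(n,\eps)$-regular for some $\eps$-adapted chart;
\item its preimage in $Y'$ is a union of $(n+m,\eps)$-regular opens for that chart.
\end{itemize}
Then, for $j\geq 1$ and $s\leq jm$, the map $H^{d+j}_?(Y^\circ,\Z/p^s)\to H^{d+j}_?(Y'^\circ,\Z/p^s)$ is killed by $p^{\lfloor B\eps\rfloor}$.
\end{prop}
\begin{proof}
We may assume $j\leq d$. Let $Z$ be the set $|Y|$ with the topology generated by the cover, and let $\lambda$ be the projection from the pro-Kummer-\'etale site of $Y$ to $Z$. Put
\[
\s R=\lambda_*\Oh^+,\qquad\s M=\lambda_*\s F,\qquad \s H=R^1\lambda_*\Oh^+.
\]
The stalks of $R^b\lambda_*\s F$ are groups $H^b(V,\s F)$, for intersections $V$ as above. Proposition \ref{PropLocal} therefore describes these sheaves.

\emph{Step 1. A lattice in degree one.} The $\s R$-module $\s L=p^{-n}\lambda_*\Omega^+$ is locally free of rank $d$. By \eqref{eqFalt} it lies in $\s H[1/p]$. There is $t=O(\eps)$ such that $p^t$ kills the torsion of $\s H$, and
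\[
p^t\s L\subset\s H/\mathrm{torsion}\subset p^{-t}\s L .
\]
The same holds on the regular opens $V'\subset Y'$, with $p^{-n-m}\Omega^+$ in place of $\s L$. Define
\[
\theta:\ \s L\xrightarrow{\ p^{2t}\ }\s H/\mathrm{torsion}\xrightarrow{\ p^t\ }\s H .
\]
The pullback to $V'$ of the image of the first arrow is divisible by $p^m$ modulo torsion. So the pullback of the image of $\theta$ lies in $p^mH^1(V',\Oh^+)$.

\emph{Step 2. Symmetrization.} Let $\s K$ be the pullback of $\tau^{\leq1}R\lambda_*\Oh^+\to\s H[-1]$ along $\theta$. It has $\cH^0(\s K)=\s R$ and $\cH^1(\s K)=\s L$. Represent it by a complex $\s K^0\to\s K^1$ with $\s K^1$ flat over $\s R$. Then $\s K^0$ is flat too. Multiplication defines
\[
\s S:=(\s K^{\otimes d}\otimes_{\s R}\s M)^{S_d}\longrightarrow\s K^{\otimes d}\otimes_{\s R}\s M\longrightarrow R\lambda_*\s F,
\]
where the invariants under the symmetric group are taken termwise.

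Locally $\s K\simeq\s R\oplus\s L[-1]$. Up to groups killed by $d!$, invariants commute with cohomology and agree with coinvariants. Hence multiplication gives a map $\cH^b(\s S)\to\bigwedge^b\s L\otimes\s M$, whose kernel and cokernel are killed by a fixed power of $d!$. Note that $v(d!)\leq d\eps$.

By graded commutativity of the cup product and Proposition \ref{PropLocal}, the cohomology sheaves of the cone of $\s S\to R\lambda_*\s F$ are killed by $p^{O(\eps)}$. They vanish in degrees below $-1$, and $d+j\leq2d$. Thus the cokernel of
\begin{equation}\label{eqSym}
H^{d+j}(Z,\s S/p^s)\longrightarrow H^{d+j}(Y,\s F/p^s)
\end{equation}
is killed by $p^{O(\eps)}$.

\emph{Step 3. D\'ecalage.} Let $\pi:|Y'|\to Z$ be the natural map, and $\nu$ the projection from the pro-Kummer-\'etale site of $Y'$ to $|Y'|$. Using Godement resolutions, represent $R\nu_*\Oh^+$ by a sheaf $\s A$ of differential graded algebras, and $R\nu_*\s F$ by an $\s A$-module $\s N$. Both are $p$-torsion-free and lie in non-negative degrees. Put
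\[
(\eta\s N)^b=\{x\in p^{mb}\s N^b: dx\in p^{m(b+1)}\s N^{b+1}\},
\]
and define $\eta\s A$ in the same way. Then $\eta\s A$ is a subalgebra of $\s A$, and $\eta\s N$ is an $\eta\s A$-module containing $\cH^0(\s N)$.

The inclusion $\eta\s A\subset\s A$ is an isomorphism on $\cH^0$, and identifies $\cH^1(\eta\s A)$ with $p^m\cH^1(\s A)$. So $\tau^{\leq1}\eta\s A$ is the fibre of $\tau^{\leq1}\s A\to(\cH^1(\s A)/p^m)[-1]$. By Step 1, the map $\pi^{-1}\s K\to\s A$ lifts to $\eta\s A$ in the derived category of $\pi^{-1}\s R$-modules. Multiplying, we find that $\pi^{-1}\s S\to\s N$ factors through $\eta\s N$.

As $s\leq jm$, the map $(\eta\s N)/p^s\to\s N/p^s$ is zero on the terms of degree at least $j$. It therefore factors through a complex concentrated in degrees $[0,j-1]$. Such a complex has no hypercohomology on $|Y'|$ in degree $d+j$. Hence the image of \eqref{eqSym} dies on $Y'$.

By \eqref{eqPrim}, the image $Q$ of the map in the statement is a finite group such that $Q\otimes\mathcal O_C$ is almost killed by $p^{B\eps}$, for a constant $B$ depending only on $d$. So $p^{\lfloor B\eps\rfloor}Q=0$.
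\end{proof}

\subsection{Vanishing modulo $p$}
If $B\eps\geq1$, Proposition \ref{PropDivisible} says nothing about $\F_p$-coefficients. The next result covers that case.

\begin{prop}\label{PropModp}
Let $\{U_\alpha\}$ be a finite cover of $\X$ by small affinoids with charts, such that $U_\alpha\cap U_\beta$ is rational in $U_\alpha$. Given $\eps$, there is an integer $m_0$ with the following property. Let $n\geq0$ and $m\geq m_0$, and let $Y'\to Y$ be a map of finite Kummer-\'etale covers of $\X$. Suppose that each $Y\times_\X U_\alpha$ has depth $\leq n+\eps$, and that each $Y'\times_\X U_\alpha$ is $(n+m,\eps)$-regular. Then $H^i_?(Y^\circ,\F_p)\to H^i_?(Y'^\circ,\F_p)$ is zero for $i>d$.
\end{prop}
\begin{proof}
We may assume $i\leq2d$. Fix $\delta<1/(4d)$ and $x\in H^i(Y,\s F/p)$. By \eqref{eqPrim} it suffices to show that $p^{2i\delta}x$ dies on $Y'$.

\emph{Step 1. A \v Cech representative.} For $k\geq n$, let $\mathfrak V^k$ be the Kummer-\'etale covering of $Y$ by the spaces $Y\times_\X U_{\alpha,k}$. Its \v Cech nerve consists of the spaces
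\[
V^k=Y\times_\X U_{\alpha_0,k}\times_\X\cdots\times_\X U_{\alpha_q,k}.
\]
These are small for the chart of $U_{\alpha_0}$.

They have depth $\leq k+a$, where $a$ depends only on $\{U_\alpha\}$ and $\eps$. Indeed, there are finitely many intersections of the $U_\alpha$, and each has finite depth. The torsors $U_{\alpha,k}\to U_\alpha$ are abelian of exponent $p^k$, so Section \ref{SubsecPadic} applies to them.

For $k'\geq k$, the map $V^{k'}\to V^k$ factors through $(V^k)_{k'}$. By Lemma \ref{LemKill}, for $k'=k+\lceil a\rceil+r$ the induced map on $H^b(-,\s F/p)$ is killed by $p^\delta$ for all $b>0$.

Let $\mathcal C^k$ be the cosimplicial complex formed by the $R\Gamma(V^k,\s F/p)$. Its totalization is $R\Gamma(Y,\s F/p)$, and $x$ comes from the totalization of $\tau^{\leq i}\mathcal C^n$. Suppose that a class comes from $\tau^{\leq b}\mathcal C^k$, with $b>0$. Then its multiple by $p^\delta$ has zero image in the totalization of $\cH^b(\mathcal C^{k'})[-b]$, and so comes from $\tau^{\leq b-1}\mathcal C^{k'}$. After $i$ steps, we find that $p^{i\delta}x$ comes from $\check H^i(\mathfrak V^k,\s F/p)$, where $k-n$ is bounded in terms of $\{U_\alpha\}$ and $\eps$.

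\emph{Step 2. Local trace elements.} Let $V'=Y'\times_\X U_\alpha$ and $y\in|V'|$. We claim that, if $m$ is large enough in terms of $\{U_\alpha\}$ and $\eps$, then $y$ has a neighbourhood $W$ with an element $w\in\s O^+(W_k)$ of trace $p^\delta$.

Put $N=n+m$. Proposition \ref{PropLocal} gives an integral function on $V'_N$ of trace $p^b$, where $b=O(\eps)$. Taking a partial trace gives such a function on the cyclic cover $V'(T_l^{1/p^N})$, for each $l$.

Let $E$ be the completed residue field of $y$, with its rank one valuation. Let $p^t$ be the ramification index of this cover along the boundary at $y$, so $t=0$ in the interior. The reduced fibre is a $\Z/p^{N-t}$-torsor over $E$. The trace of a function evaluates at $y$ to $p^t$ times its trace on this torsor. Hence $t\leq b$, and the torsor has $\dd\leq b$.

If $N-k$ is large enough, the fibre of $V'(T_l^{1/p^k})$ is the subtorsor of degree $p^k$, and it has $\dd<\delta/d$ by Lemma \ref{LemCyclic}. It thus contains an element of positive valuation whose trace has valuation less than $\delta/d$. Approximate this element by a function. Over a small neighbourhood $W$ of $y$, the function is integral and its trace divides $p^{\delta/d}$ in $\s O^+(W)$. The product of these functions over $l$, suitably rescaled, is the required $w$.

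\emph{Step 3. Conclusion.} Let $\check{\s C}$ be the complex of sheaves on $|Y'|$ that sends $W$ to the \v Cech complex of $\mathfrak V^k\times_YW$ with coefficients in $\s F/p$. By Step 1, the pullback of $p^{i\delta}x$ to $Y'$ comes from $H^i(|Y'|,\check{\s C})$.

For $W$ as in Step 2, $W_k$ is a member of the covering. Given a cochain, restrict its first variable to $W_k$, multiply by $w$, and sum over $\Gamma/\Gamma_k$. In positive degrees this operation is a homotopy between $p^\delta$ and $0$. So $\cH^b(\check{\s C})$ is killed by $p^\delta$ for $b>0$. Since $i>d$, we also have $H^i(|Y'|,\cH^0(\check{\s C}))=0$. Therefore $H^i(|Y'|,\check{\s C})$ is killed by $p^{i\delta}$.
\end{proof}

\section{Vanishing for Shimura varieties}\label{SecShimura}

\subsection{Arbitrary Shimura varieties}\label{SubsecGeneral}
Let $\X$ be a smooth projective toroidal compactification with strict normal crossings boundary, at a neat level $K^pK_p$. Let $\widetilde\X\to\X$ be the pro-Kummer-\'etale tower at $p$, and $\Fl$ the flag variety over $C$. We use the following result.

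\begin{theo}[{\cite[Theorems 4.2.1 and 5.1.4]{RC}}]\label{TheoRC}
There are a $K_p$-equivariant period map $\pi_{\mathrm{HT}}:\widetilde\X\to\Fl$ and an extension of $\G$-equivariant vector bundles
\[
0\to\s O_{\Fl}\to\mathcal W\to\mathfrak n^{0,\vee}\to0
\]
whose pullback to $\widetilde\X$ is $K_p$-equivariantly isomorphic to the Faltings extension \eqref{eqFalt}.
\end{theo}

Cover $\Fl$ by finitely many affinoids. Choose $n_0$ such that they are all stable under an affinoid subgroup of $\G$ containing $K_{n_0}$. We take $\X$ at level $K_0^pK_{n_0}$. For $K^p\subset K_0^p$ and $n\geq n_0$, let $Y_{K^p,n}\to\X$ be the finite Kummer-\'etale cover that extends $\Sh_{K^pK_n}$.

Choose a finite cover $\{U_\alpha\}$ of $\X$ by small affinoids with charts, defined over a finite extension $L/\Q_p$. We require that $\Omega^+$ be free on $U_\alpha$, and that the preimage $\widetilde U_\alpha\subset\widetilde\X$ map into one of the chosen affinoids of $\Fl$. We can also arrange that $U_\alpha\cap U_\beta$ is rational in $U_\alpha$. Indeed, the opens $\{|f_l|\leq|f_0|\text{ for all }l\}$, where the $f_l$ are sections of a power of an ample line bundle without common zero, form a basis with this property.

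\begin{prop}\label{PropRegular}
There is $\eps$ such that the charts are $\eps$-adapted and the following holds. Let $U\subset U_\alpha$ be an intersection of members of the cover. Then $Y_{K^p,n}\times_\X U$ is $(n,\eps)$-regular for the chart of $U_\alpha$, for all $K^p\subset K_0^p$ and $n\geq n_0$.
\end{prop}
\begin{proof}
The charts are $\eps$-adapted for large $\eps$, by quasi-compactness.

\emph{Step 1. Depth.} A component of $\X^\circ$ is the quotient of a Hermitian domain by an arithmetic subgroup of $\G(\Q)$. Intersecting these subgroups with $\G^{\mathrm{der}}(\Q)$ defines a finite Kummer-\'etale cover $\X^1\to\X$. Over $\X^1$, the tower of all levels is induced from a torsor under $K_0^pK_{n_0}\cap\G^{\mathrm{der}}(\mathbb A_f)$. By Lemma \ref{LemTransfer} there is $a$ such that discs of depth $a$ exist in $U$ and lift to $\X^1$.

The adjoint representation defines $\ell$-adic local systems of fixed rank on the canonical model over $L$. By Proposition \ref{PropTame}, after increasing $a$ they are trivial on these discs for all $\ell\neq p$. The prime-to-$p$ component of the monodromy on a lifted disc then lies in the centre of $\G^{\mathrm{der}}(\mathbb A_f^p)$. That group is abelian of finite exponent, so this component becomes trivial after one more increase of $a$.

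We may also assume that the $p$-adic component is trivial modulo $p^4$, since this concerns a single finite cover. By Lemma \ref{LemPadic}, the monodromy on the disc of depth $a+n$ lies in $\{1\}\times K_n$. So $Y_{K^p,n}$ splits over that disc.

\emph{Step 2. Kummer classes.} By pullback it suffices to treat $K^p=K_0^p$ and $U=U_\alpha$. Choose a splitting $\sigma$ of $\mathcal W\to\mathfrak n^{0,\vee}$ on the affinoid that contains $\pi_{\mathrm{HT}}(\widetilde U)$. The function $k\mapsto k\sigma-\sigma$ is rigid analytic and vanishes at $1$. So there is a constant $b$ such that it has valuation at least $n-b$ on $K_n$, for all $n\geq n_0$.

By Theorem \ref{TheoRC}, $\sigma$ gives lifts $\widehat\omega_i\in\s E(\widetilde U)$ of the invariant sections $d\log T_i$. After increasing $b$, they satisfy
\[
k\widehat\omega_i-\widehat\omega_i\in p^{n-b}\Oh^+(\widetilde U)\qquad(k\in K_n).
\]
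The difference $z_i=\omega_i-\widehat\omega_i$ is a section of $\Oh$ on the product of $\widetilde U$ and the Kummer tower. This space is quasi-compact, so $p^\eps z_i$ is integral for some $\eps\geq b$. For $(k,\gamma)\in K_n\times\Gamma$,
\[
p^\eps\gamma_i=\big((k,\gamma)-1\big)(p^\eps z_i)+p^\eps(k\widehat\omega_i-\widehat\omega_i).
\]
The first term is an integral coboundary, and the second is $p^n$ times an integral cocycle. Hence $p^\eps e_i\in p^nH^1(Y_{K^p,n}\times_\X U,\Oh^+)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoMain}]
Take $\eps$ as in Proposition \ref{PropRegular}, and $m_0$ as in Proposition \ref{PropModp}. Put $t=\lfloor B\eps\rfloor$. A \emph{step} means passing from $K_n$ to $K_{n+1}$. After $n_0$ steps we may assume $n\geq n_0$. By Proposition \ref{PropModp} and d\'evissage, every class of degree greater than $d$ with coefficients in $\Z/p^t$ dies after $tm_0$ steps.

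Let $x\in H_?^{d+j}(\Sh_{K^pK_n},\Z/p^s)$. The obstruction to lifting $x$ modulo $p^{s+t}$ lies in $H_?^{d+j+1}(-,\Z/p^t)$. So after $tm_0$ steps $x$ has a lift $\tilde x$. After $tm_0$ further steps, the reduction of $\tilde x$ modulo $p^t$ vanishes. Then $\tilde x$ comes from the inclusion $\Z/p^s\to\Z/p^{s+t}$, and so $x=p^tx'$ for some class $x'$ modulo $p^s$. By Proposition \ref{PropDivisible}, $p^tx'$ dies after $m$ more steps. We can take $c=n_0+2tm_0$.
\end{proof}

\subsection{Shimura varieties of Hodge type}\label{SubsecHodge}
At primes of good reduction we can make $\eps$ proportional to $1/(p-1)$.

\begin{prop}\label{PropAbelian}
For each $g$ there is $p_0(g)$ such that the following holds for $p\geq p_0(g)$. Let $\mathfrak X$ be smooth and projective over $\mathcal O_C$, of relative dimension $d\geq 1$, with a relative strict normal crossings divisor. Let $\mathcal A/\mathfrak X$ be a semi-abelian scheme of dimension $g$. Assume that, away from the divisor, it is abelian with a polarization of degree prime to $p$. Assume also that the Kodaira--Spencer map
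\[
\mathrm{KS}:\ T_{\mathfrak X}(-\log)\to\Hom(\omega,\Lie\mathcal A),\qquad\omega=(\Lie\mathcal A)^\vee,
\]
is locally split injective.

Let $Y'\to Y$ be a map of finite Kummer-\'etale covers of the generic fibre $\X$. Suppose that $\mathcal A[p^n]$ is constant on $Y^\circ$, and that $Y$ is split by the cover trivializing $\mathcal A[Np^n]$ for some $N$ prime to $p$. Suppose the same for $Y'$, with $n+m$ in place of $n$. Then $H_?^{d+j}(Y^\circ,\Z/p^s)\to H_?^{d+j}(Y'^\circ,\Z/p^s)$ is zero for $j,m\geq1$ and $s\leq jm$.
\end{prop}
\begin{proof}
Put $\eps_0=2/(p-1)$. In this proof the implied constants may depend on $g$. Note that $d\leq g^2$. We assume throughout that $p$ is large in terms of $g$.

Let $\Omega^+$ come from $\mathfrak X$. Cover $\mathfrak X$ by finitely many affine opens with \'etale charts, on which $\omega$ is free. Let $U$ be the generic fibre of the formal completion of an intersection of these. By the infinitesimal lifting property, $U$ has depth $\leq a$ for all $a>0$, and its discs of depth $a$ are constant modulo $p^a$. In particular, $U$ is $(0,\eps_0)$-regular.

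\emph{Step 1. Depth.} Consider a disc of depth $n+\eps_0$ at a point whose reduction lies outside the boundary, and let $R$ be its ring of integral functions. Modulo $p^{n+\eps_0}$, the abelian scheme $\mathcal A_R$ agrees with its fibre at the centre. So $\mathcal A[N]$ is constant on the disc.

Reduce a $p^n$-torsion point of the central fibre modulo $p^{n+\eps_0}$, and lift it to $x\in\mathcal A(R)$. For $b>1/(p-1)$, the logarithm identifies the kernel of reduction modulo $p^b$ with $p^b\Lie\mathcal A_R$. Hence $p^nx=p^ny$ for some $y\equiv0\bmod p^{\eps_0}$. Then $x-y$ is a $p^n$-torsion section through the given point. So $\mathcal A[p^n]$ is constant on the disc as well.

The points considered determine the valuation of functions on $Y\times_\X U$, because the complement of the boundary is dense in the special fibre. By Lemma \ref{LemTransfer}, $Y\times_\X U$ has depth $\leq n+2\eps_0$.

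\emph{Step 2. The Hodge--Tate extension.} Let $\mathbb L$ be the Tate module of $\mathcal A$. Consider the Hodge--Tate sequence
\[
0\to\Lie\mathcal A\otimes\Oh\to\mathbb L\otimes\Oh\to\omega\otimes\Oh\to0.
\]
By the de Rham comparison, it is obtained up to sign from \eqref{eqFalt} by means of $\mathrm{KS}$; see the proof of \cite[Theorem 5.1.4]{RC}. Thus its class on $U$ is $\pm\sum_i\mathrm{KS}(\partial_i)e_i$.

Let $\s P$ and $\s Q$ be the kernel and the image of the Hodge--Tate map on $\mathbb L\otimes\Oh^+$. By a theorem of Fargues \cite{Far}, extended over the boundary in \cite[Section 1]{PS},
\[
p^{1/(p-1)}\omega\otimes\Oh^+\subset\s Q\subset\omega\otimes\Oh^+.
\]
The Weil pairing identifies $\s P$ with the dual of $\s Q$, so $p^{\eps_0}\s P\subset\Lie\mathcal A\otimes\Oh^+$.

Pull back the extension $\s P\to\mathbb L\otimes\Oh^+\to\s Q$ along $p^{\eps_0}:\omega\otimes\Oh^+\to\s Q$, and push it out along $p^{\eps_0}:\s P\to\Lie\mathcal A\otimes\Oh^+$. Applying a left inverse of $\mathrm{KS}$ gives classes $\kappa_i\in H^1(U,\Oh^+)$, equal to $\pm p^{2\eps_0}e_i$ up to torsion. By Proposition \ref{PropLocal}, this torsion is killed by $p^{O(\eps_0)}$.

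\emph{Step 3. Regular opens.} Suppose that $n\geq1$. Choose a basis $l_1,\dots,l_{2g}$ of $\mathbb L/p^n$ on $Y$. For $J\subset\{1,\dots,2g\}$ of size $g$, let $f_J$ be the corresponding minor of the Hodge--Tate map. It is a section of $\det\omega\otimes\s O^+/p$. At each point, some $f_J$ has valuation at most $g\eps_0<1$. The loci $Y_J$ where $|f_J|$ is maximal among the minors form an open cover of $Y$. Their intersections over $U$ become rational in the Kummer tower, so they are small.

On $Y_J$, the $l_t$ with $t\in J$ map to a basis of $\s Q/p^n$, by Cramer's rule. So the extension of Step 2 splits modulo $p^n$ there. Hence $\kappa_i$, and with it $p^{O(\eps_0)}e_i$, is divisible by $p^n$ on $Y_J\times_\X U$.

It remains to bound the depth of $Y_J\times_\X U$. A closed polydisc is isomorphic to the subgroup $D_{\eps_0}$ of the unit torus, which is $(0,\eps_0)$-regular. So the torsion in its $H^1(\Oh^+)$ is killed by $p^b$, for some $b=O(\eps_0)$. On a disc of depth $n+2\eps_0$ in $Y\times_\X U$, the sections $p^bf_J$ therefore lift to integral functions. Put $b'=b+(g+1)\eps_0$, which is less than $1$. These functions are constant modulo $p^{b'}$ on the concentric disc of depth $n+2\eps_0+b'$. So that disc lies in $Y_J$ whenever its centre does.

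\emph{Step 4. Conclusion.} We have found $\eps=O(\eps_0)$ such that all intersections of the opens $Y_J\times_\X U$ are $(n,\eps)$-regular. If $n=0$, use the opens $Y\times_\X U$ instead. The same construction applies to $Y'$ and $n+m$. Thus the hypotheses of Proposition \ref{PropDivisible} hold. For $p$ large in terms of $g$ we have $B\eps<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoHodge}]
Choose a smooth projective toroidal compactification of $\Sh_{K(3)}$ over a number field, with strict normal crossings boundary, which maps to a toroidal compactification of a Siegel variety. The universal abelian scheme extends to a semi-abelian scheme $\mathcal A$. Its Kodaira--Spencer map is locally split injective, because it identifies the log tangent bundle with an automorphic subbundle of $\Hom(\omega,\Lie\mathcal A)$ \cite[Proposition 5.1.3]{RC}.

These data spread out, and give the hypotheses of Proposition \ref{PropAbelian} for almost all $p$. On $\Sh_{K^pK_n}$ the group $\mathcal A[p^n]$ is constant, and $K^pK_n$ contains $K(Np^n)$ for some $N$ prime to $p$. This proves the first assertion.

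For the second, let $c_p$ be the constant of Theorem \ref{TheoMain} at $p$, taken to be zero for almost all $p$. Put $N_0=\prod_pp^{c_p}$, and treat each prime factor of $M$ separately.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CoroSiegel}]
We may assume $p_0(g)>2g+1$. Choose a prime $\ell\nmid2Np$ which is a primitive root modulo $p$. Then $p$ does not divide $|\mathrm{Sp}_{2g}(\F_\ell)|$. So restriction from $\Gamma(Np)$ to $\Gamma(N\ell p)$ is injective on mod $p$ cohomology. Now apply Proposition \ref{PropAbelian} to a compactification of Faltings--Chai \cite[Chapters IV and V]{FC} at level $\ell$, and to its covers of levels $N\ell$ and $N\ell p$.
\end{proof}

\subsection{Mod $p$ Betti numbers}\label{SubsecBetti}

\begin{proof}[Proof of Corollary \ref{CoroBetti}]
By Poincar\'e duality we may assume $i>d$. Let $b_n$ be the dimension of $H^i_?(\Sh_{K^pK_n},\F_p)$ divided by $\deg(\Sh_{K^pK_n}/\Sh_{K_0^pK_0})$. Lifting a triangulation of the Borel--Serre compactification bounds $b_n$ independently of $K^p$ and $n$.

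Let $n\geq1$ and $n'=n+c+1$. The cover $\Sh_{K^pK_{n'}}\to\Sh_{K^pK_n}$ is a torsor under a $p$-group $P$ of order at most $q=p^{(c+1)h^2}$. The cohomology at level $n'$ is computed by a minimal complex $F^\bullet$ of finite free $\F_p[P]$-modules. The subcomplex $(F^\bullet)^P$ has zero differentials and computes the cohomology at level $n$.

By Theorem \ref{TheoMain}, $(F^i)^P$ consists of coboundaries. So the dimension of $H^i(F^\bullet)$ is at most $(|P|-1)\dim(F^i)^P$. This says that $b_{n'}\leq(1-1/q)b_n$, and the corollary follows by iteration.
\end{proof}

\end{document}
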